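# A LIMIT LAW FOR THE LARGEST DISC COVERED BY A PLANAR RANDOM WALK

Claude

*Autonomous unpublished manuscript*

We prove that the radius of the largest disc covered in $n$ steps by simple random walk on $\mathbb Z^2$, divided by $n^{1/4}(\log n)^{-1/8}$, converges in law to a nondegenerate limit. The limit is a Fréchet variable of index 8, multiplied by the eighth root of the total mass of critical Brownian multiplicative chaos. A similar limit law holds for the walk stopped on leaving a large disc. This sharpens the estimate $n^{1/4+o(1)}$ of Dembo, Peres and Rosen.

**1. Introduction.** Let $(S_i,i\ge0)$ be simple random walk (SRW) on $\mathbb Z^2$ with $S_0=0$. Write $D(x,r)=\{v\in\mathbb Z^2:|v-x|<r\}$ and let $\tau(r)$ be the exit time from $D(0,r)$. Let $\widetilde{\mathcal R}(n)$ be the largest $\rho$ such that some disc $D(x,\rho)$, $x\in\mathbb Z^2$, lies in $\{S_0,\dots,S_n\}$, and put $\mathcal R(r)=\widetilde{\mathcal R}(\tau(r))$. Answering a question of Révész [22], Dembo, Peres and Rosen [9] proved that almost surely

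$$\widetilde{\mathcal R}(n)=n^{1/4+o(1)},\qquad \mathcal R(r)=r^{1/2+o(1)}.\tag{1.1}$$

We find the exact order of these radii and their limit laws.

Let $W$ be planar Brownian motion started at $0$, and let $\tau_\lambda$ be its exit time from the disc of radius $\lambda$. Let $\mathsf L_{\xi,\varepsilon}(\vartheta)$ be the occupation density of $|W-\xi|$ at $\varepsilon$, up to time $\vartheta$. For an integer $K$ put

$$X_K^\vartheta(\xi)=\big(e^K\mathsf L_{\xi,e^{-K}}(\vartheta)\big)^{1/2},\qquad
\mu_K^\vartheta(d\xi)=\sqrt K\,e^{-2K}(2K-X_K^\vartheta)\,e^{2X_K^\vartheta}\mathbb 1_{\{X_K^\vartheta>0\}}\,d\xi .$$

Jego ([14], Theorem 1.1) proved that $\mu_K^{\tau_\lambda}$ converges weakly in probability to a nonatomic positive measure with total mass in $(0,\infty)$, the *critical Brownian multiplicative chaos*. Let $Z$ be its total mass for $\lambda=1$. In Section 6 we deduce that the total mass of $\mu_K^1$ also converges in probability, to a limit $\widetilde Z\in(0,\infty)$.

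THEOREM 1.1. *There is a constant $\kappa\in(0,\infty)$ such that for every $\alpha>0$,*

$$\lim_{n\to\infty}\mathbf P\Big(\widetilde{\mathcal R}(n)\le\alpha\,\frac{n^{1/4}}{(\log n)^{1/8}}\Big)=\mathbf E\exp\Big(-\frac{\kappa\widetilde Z}{2\alpha^8}\Big),\tag{1.2}$$

$$\lim_{r\to\infty}\mathbf P\Big(\mathcal R(r)\le\alpha\,\frac{r^{1/2}}{(\log r)^{1/8}}\Big)=\mathbf E\exp\Big(-\frac{\kappa Z}{\alpha^8}\Big).\tag{1.3}$$

The constant $\kappa$ arises as a limit, and we have no closed form for it. We also obtain a quantitative form of the almost sure statement (1.1).

THEOREM 1.2. *Almost surely,*

$$\log\widetilde{\mathcal R}(n)=\tfrac14\log n+O(\log\log n),\qquad \log\mathcal R(r)=\tfrac12\log r+O(\log\log r).$$

We know of no earlier refinement of (1.1). Collin and Popov [8] study deviation probabilities for the largest covered disc, at the level of exponents. Much more is known about two related problems. For planar cover times, the second-order term was found in [3, 1], tightness in [5, 16], and limit laws in [17, 11, 24]. For Brownian thick points, tightness is due to Rosen [23], and a limit law for the most visited site of the walk is conjectured in [14].

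These two problems explain the form of Theorem 1.1. Measure the activity of the walk around a disc by the square root $X$ of its suitably normalized local time on the boundary circle. Put $\ell=\log\rho$ and $k=\log(r/\rho)$. Among the discs of radius $\rho$ in $D(0,r)$, the largest value of $X$ is $2k-\log k+O(1)$. To cover one such disc requires $X=m(\ell)+O(1)$, where

$$m(\ell)=2\ell-\tfrac12\log\ell .$$

The two values agree when $\rho\asymp r^{1/2}(\log r)^{-1/8}$. Multiplying $\rho$ by $\alpha$ opens a gap of $4\log\alpha$ between them, and a gap $u$ is overcome at exponential cost $e^{-2u}$. This gives the index 8.

The difficulty is that decoupling the walk at nearby scales normally loses polynomial factors, which a limit law cannot afford. We therefore compare a disc spanning $H$ logarithmic scales only with discs spanning about $\sqrt H$ scales. In one such step, polynomial losses are absorbed by a barrier at distance $H^{1/10}$. A certain weighted integral of the covering probability is preserved up to errors that are summable over the steps.

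Trapping this probability between two killed heat flows is Bramson's idea [6], and the passage from tail asymptotics to a limit law follows the pattern of [7]. An iterated reduction of scales appears, in another setting, in [2]. Our decoupling is a form of the soft local time method of Popov and Teixeira [20].

As input we need the law of the unvisited set of a wired disc near its cover time (Proposition 5.1). This is a version for subsets of the limit theorem of Louidor and Saglietti [17], and we claim no novelty for it. It follows from the same argument as our main result, so we prove the two side by side. Section 2 contains the tools, Section 3 the iteration, and Section 4 a Poisson approximation. Sections 5 and 6 apply them to unvisited vertices and to covered discs, and Section 7 proves Theorem 1.2.

Throughout, $c,C$ are positive constants that may change from line to line. Standard potential theory, Harnack estimates and strong approximation for the SRW are taken from [15].

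**2. Local times and decoupling.** Give each edge conductance $1/(2\pi)$ and replace it by a segment. The walk is then the trace of Brownian motion on the resulting cable system [18]. Finitely many cable points may always be declared vertices, so we use the language of finite networks. The words *visited* and *covered* refer to lattice points only.

Local times $L(v)$ are normalized so that their mean before leaving $D$ is the Green function $G_D$. We write $L(\mu)=\sum_v\mu(v)L(v)$. For $D=D(0,R)$ we have $G_D\le\log R+C$, $G_D(0,0)=\log R+O(1)$, and

$$G_D(x,v)=\log\frac R{|v-x|}+O\Big(\frac{|x|}R+\frac1{|v-x|}\Big),\qquad |x|\le R/2.\tag{2.1}$$

Identify the boundary of $D$ to a single vertex. The *wired walk in $D$ at level $X$* starts at this vertex and stops when its local time there reaches $t=X^2/2$. By the generalized second Ray–Knight theorem [13], it can be coupled with centered Gaussian fields $\phi,\phi'$ of covariance $G_D$, with $\phi$ independent of the walk, so that

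$$L+\tfrac12\phi^2=\tfrac12(\phi'+X)^2.\tag{2.2}$$

LEMMA 2.1. *Consider the wired walk in $D=D(0,R)$ at level $X$.*

(a) *If $\mu$ is a probability measure with $G_D\mu\le\gamma$, then $\mathbf P(|\sqrt{2L(\mu)}-X|\ge u)\le2e^{-u^2/2\gamma}$.*

(b) *If $\mu$ is a signed measure of total mass zero, $\mathcal E=\langle\mu,G_D\mu\rangle$ and $X+\log R\le C\ell$, then $\mathbf E\exp\big(c|L(\mu)|/(\ell\sqrt{\mathcal E})\big)\le C$.*

PROOF. By (2.2), as long as $G_D^{-1}-\lambda\mu$ is positive definite,

$$\log\mathbf Ee^{\lambda L(\mu)}=t\lambda\mu(1)+t\lambda^2\langle\mu,(G_D^{-1}-\lambda\mu)^{-1}\mu\rangle .$$

In (a), the operator $f\mapsto G_D(f\mu)$ on $L^2(\mu)$ has spectrum in $[0,\gamma]$. The right side is thus at most $t\lambda/(1-\lambda\gamma)$ for all $\lambda<1/\gamma$, and we optimize in $\lambda$.

For (b), let $\mathcal D$ be the Dirichlet form. If $f$ vanishes on $\partial D$, then

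$$|\mu(f^2)|=|\mathcal D(G_D\mu,f^2)|\le2\|f\|_\infty\sqrt{\mathcal E\,\mathcal D(f,f)}\le C\sqrt{\ell\mathcal E}\,\mathcal D(f,f).$$

So for $|\lambda|=c/(\ell\sqrt{\mathcal E})$ we have $G_D^{-1}-\lambda\mu\ge\frac12G_D^{-1}$, and the right side is at most $2t\lambda^2\mathcal E\le C$. □

Fix $x\in D$ and put $g=G_D(x,\cdot)$ and $U_j=\{g>j\}$. Let $\pi_j$ be the probability measure on $\partial U_j$ with $G_D\pi_j=g\wedge j$. Along the wired walk, $g$ is a time change of reflected Brownian motion on $[0,g(x)]$, whose local time at $j$ is $2L(\pi_j)$. By the classical Ray–Knight theorem,

$$X_j^x=\sqrt{2L(\pi_j)}$$

is a zero-dimensional Bessel process started at $X$. On $\{X_T>0\}$, its law on $[0,T]$ has density

$$(X_0/X_T)^{1/2}\exp\Big(-\frac38\int_0^TX_j^{-2}\,dj\Big)\tag{2.3}$$

with respect to Brownian motion killed at zero (see [4], Section 2). Let $\mathcal O_j^x$ be the $\sigma$-algebra generated by the reflected Brownian motion with its parts above $j$ excised. It determines $(X_i^x)_{i\le j}$ and the number of excursions from $\partial D$ that reach $\overline U_j$.

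Next let $A=D(x,R)$, and let $B$ be a closed set within distance $\theta R$ of $x$, where $\theta\le1/10$ and $\theta R$ is large. Let $\pi_A$ be the exit law from $A$ starting at $x$. For $w\in B$, let $e(w)$ be the rate, per unit of local time at $w$, of excursions that leave $A$ without returning to $B$. Let $\mu_w$ be their exit law.

LEMMA 2.2. (a) *Uniformly, $\mu_w/\pi_A=1+O(\delta)$, where $\delta=\theta\log(1/\theta)$.*

(b) *Consider a wired walk as in Lemma 2.1(b), in a disc $D\supset A$ with $G_D\pi_A\le\gamma$. Then $V=\max_w|L(\mu_w)-L(\pi_A)|$ satisfies $\mathbf E\exp\big(cV/(\ell\delta\sqrt\gamma)\big)\le C$.*

PROOF. For $z$ in the annulus $2\theta R\le|z-x|\le4\theta R$, let $P(z)$ be the probability of leaving $A$ before hitting $B$, and let $\mu_z$ be the exit law given this event. We have $P(z)\ge c/\log(1/\theta)$. From any point within $4\theta R$ of $x$, the unconditioned exit law is $(1+O(\theta))\pi_A$. Subtracting the paths that hit $B$ gives $P(z)\mu_z=(P(z)+O(\theta))\pi_A$. Each $\mu_w$ is a mixture of the $\mu_z$ with $z\in\partial D(x,3\theta R)$, so (a) follows.

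The functions $P(z)$ and $P(z)L(\mu_z-\pi_A)$ are harmonic off $B$. By the Harnack and mean value inequalities, $V$ is at most $C$ times the average of $|L(\mu_z-\pi_A)|$ over the annulus. Each $\mu_z-\pi_A$ has energy at most $C\delta^2\gamma$. Now use Jensen's inequality and Lemma 2.1(b). □

LEMMA 2.3. *Let $(A_i,B_i)$ be pairs as above, where the discs $A_i\subset D$ have disjoint closures. There are independent increasing families $(\mathcal I_t^i)_{t\ge0}$ with the following properties.*

* *The set $\mathcal I^i_t$ has the law of the part of $B_i$ visited by the wired walk in $A_i$ at level $\sqrt{2t}$.*
* *The part of $B_i$ visited by the wired walk in $D$ lies between $\mathcal I^i_{t_-}$ and $\mathcal I^i_{t_+}$, where $t_-=\min_wL(\mu_w)$ and $t_+=\max_wL(\mu_w)$.*
* *If all $\overline A_i\subset U_j$, the families are independent of $\mathcal O_j^x$.*

PROOF. Run the wired walk forever, and regard each excursion from $\partial A_i$ into $A_i$ as an instantaneous jump. If it hits $B_i$, first at $w$, mark it with its path from $w$ onward. By reversibility, such excursions start from $v\in\partial A_i$ at rate $e(w)\mu_w(v)$ per unit of local time at $v$. So the number of entrances at $w$ has the continuous compensator $e(w)L(\mu_w)$, and the marks are fresh walks from $w$.

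Run each of these counting processes in its own clock $L(\mu_w)$. By Meyer's theorem [19] they become independent marked Poisson processes with rates $e(w)$. Let $\mathcal I_t^i$ be the set visited by the marks with clock value at most $t$. For the wired walk in $A_i$ all the clocks equal $t$, so the first two properties hold.

For the third, note that the martingale part of $g\wedge j$ is constant during the collapsed excursions, and so remains continuous. It is therefore orthogonal to the compensated counting processes. Multiplying the corresponding exponential martingales, as in [19], shows that its Dambis–Dubins–Schwarz Brownian motion is independent of the marked Poisson processes. This Brownian motion determines $\mathcal O^x_j$. □

We now introduce the two problems.

**(U)** A *success* is an unvisited vertex. Put $\rho=1$ and $M(h)=2h$.

**(C)** For large $\rho$, a *success* is a vertex $x$ such that $D(x,\rho)$ is covered. Put $\ell=\log\rho$, $m=m(\ell)$ and $M(h)=m-2h$.

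A disc of radius $\rho e^h$ has *height* $h$. The *deficit* of a level $X$ at height $h$ is $X-M(h)$ in (U) and $M(h)-X$ in (C). Let $\mathbf P_{h,y}$ be the law of the wired walk in $D(0,\rho e^h)$ at the level with deficit $y$, or at level zero if that level is negative. Call an event *favorable* if it is decreasing in the visited set in (U), or increasing in (C). Its probability then decreases in $y$. Under $\mathbf P_{H,y}$, let $Y_j^x$ be the deficit of $X_j^x$ at height $H-j$.

We measure errors by a large parameter $\nu$ and write $\bar y=y\wedge10\nu$. Heights will be at most $2\nu$ and starting levels at most $C\ell$. Here $\nu\le C\ell$ in (C), and we set $\ell=\nu$ in (U). Lemmas 2.1(b) and 2.2(b) show that each of the bounds

$$\begin{aligned}|L(\mu)-L(\mu')|&\le\ell\nu^{-3}&&\text{for probability measures with }\|G_D(\mu-\mu')\|_\infty\le C\nu^{-12},\\ V&\le\ell\nu^{-3}&&\text{for }\theta=\nu^{-12},\end{aligned}\tag{2.4}$$

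fails with probability at most $e^{-\nu^2}$.

A change of $2\ell\nu^{-3}$ in a local time changes the truncated deficit $\bar y$ by at most $C/\nu$. This is clear if $\nu\ge\ell/100$. Otherwise we are in (C), and a deficit below $10\nu$ means a level above $\ell$.

In particular, suppose that $|x|,|x'|\le\nu^{-14}\rho e^H$, $H-j\ge40\log\nu$ and $|x-x'|\le C\nu^{-14}\rho e^{H-j}$. Then (2.1) and (2.4) give

$$\mathbf P_{H,y}\big(|\bar Y_j^x-\bar Y_j^{x'}|>1\big)\le e^{-\nu^2}.\tag{2.5}$$

LEMMA 2.4. *Let $|x|\le\nu^{-14}\rho e^H$, $j\ge1$ and $h=H-j-\nu^{-12}\ge40\log\nu$. Let $E$ be a favorable event determined by the visits to $D(x,\nu^{-12}\rho e^h)$, and let $q(z)$ be the $\mathbf P_{h,z}$-probability of its translate by $-x$. Under $\mathbf P_{H,y}$ there is an event $\mathcal N$ of probability at most $2e^{-\nu^2}$ such that*

$$\mathbf P(E\setminus\mathcal N\mid\mathcal O_j^x)\le q(\bar Y_j^x-C/\nu),$$

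$$\mathbf P(E\cup\mathcal N\mid\mathcal O_j^x)\ge q(Y_j^x+C/\nu)\quad\text{on }\{Y^x_j\le9\nu\}.$$

PROOF. Take $A=D(x,\rho e^h)$ and $\theta=\nu^{-12}$. By (2.1), $\overline A\subset U_j$ and $\|G_D(\pi_A-\pi_j)\|_\infty\le C\nu^{-12}$. By (2.4), outside an event $\mathcal N$ as stated, every $L(\mu_w)$ is within $2\ell\nu^{-3}$ of $L(\pi_j)$. Apply Lemma 2.3. □

**3. The iteration.** Let $\mathsf S_x$ be the event that $D(x,\rho/2)$ contains a success. In this section and the next we assume two rough estimates, uniformly in large $H$ and, in (C), in large $\rho$ with $H\le2\ell$. They are verified for (U) in Section 5, and then for (C) in Section 6.

**(A)** For $|x|\le\rho e^H/2$ we have $\mathbf P_{H,y}(\mathsf S_x)\le(H+|y|)^Ce^{-2H-2y}$. If $y\ge H^{3/5}$, then $\mathbf P_{H,y}(\mathsf S_x)\le e^{-2H-2y-y^{1/4}}$.

**(B)** With $h_*=40\log H$, there is $a\in[-C\log H,0]$, equal to $0$ in (U), such that $\mathbf P_{h_*,a+3}(0\text{ is a success})\ge H^{-C}$.

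In (C) we call $H$ *admissible* if $M(H)\ge\ell^{3/4}$. In (U) every $H$ is admissible. Let $Q_H=[0,\mathsf s_H)^2\cap\mathbb Z^2$ with $\mathsf s_H=\lfloor\rho e^H\lceil H\rceil^{-60}\rfloor$, and let $q_H(y)$ be the $\mathbf P_{H,y}$-probability that $Q_H$ contains a success.

Put $\chi_H=\sqrt{M(H)}$ in (U) and $\chi_H=\sqrt{M(H)/m}$ in (C), so that $H^{-1}\le\chi_H\le H$ for large admissible $H$. Define $f_H$ by

$$q_H(y)=\frac{|Q_H|}{\rho^2e^{2H}}\,\chi_He^{-2y}f_H(y),\qquad |y|\le H^{3/5},\tag{3.1}$$

and $f_H(y)=0$ otherwise. By (A), $f_H\le H^C$. The almost preserved quantities are

$$u_H=\int(y+2H^{2/5})_+f_H(y)\,dy,\qquad w_H=\int(y-2H^{2/5})_+f_H(y)\,dy.$$

PROPOSITION 3.1. *For large admissible $H$ we have $c\le w_H\le C$, and $|w_H-w_h|\le Ch^{-1/10}$ for large $h\le\sqrt H$. Moreover, $f_H(y)\le C(|y|+H^{1/10})H^{-3/2}$ for all $y$, and as $H\to\infty$,*

$$f_H(y)=(1+o(1))\sqrt{2/\pi}\;w_H\,yH^{-3/2}\quad\text{uniformly for }H^{0.105}\le y\le H^{0.45}.$$

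This follows from two lemmas whose proofs close the section. Put $b=H^{1/10}$ and $\Pi_H(y)=\sqrt{2/\pi}\,H^{-3/2}e^{-y^2/2H}$.

LEMMA 3.2. *For large admissible $H$, $H^{1/4}\le H'\le H^{1/2}$ and $|y|\le H^{3/5}$,*

$$f_H(y)\le(1+CH^{-1/10})\,u_{H'}\,(y+2b)_+\Pi_H(y)+H^{-10},$$

$$f_H(y)\ge(1-CH^{-1/10})\,w_{H'}\,(y-2b)_+\Pi_H(y)-e^{-b/2}.$$

LEMMA 3.3. *For large admissible $H$, $w_H\ge\exp(-3H^{1/4})$.*

PROOF OF PROPOSITION 3.1. Since $\int_0^\infty y^2\Pi_H(y)\,dy=1$, integrating Lemma 3.2 gives

$$u_H\le(1+CH^{-1/10})u_{H'}+H^{-8},\qquad w_H\ge(1-CH^{-1/10})w_{H'}-e^{-b/3}.$$

Any $H\ge h^2$ is joined to $h$ by a chain of heights in which each term lies between the square and the fourth power of its predecessor. The errors along such a chain sum to $O(h^{-1/10})$.

Starting from one fixed $h$ shows that $u_H\le C$. Lemma 3.2 then gives the upper bound on $f_H$, and also

$$0\le u_H-w_H\le4H^{2/5}\int f_H\le CH^{-1/10}.$$

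Chaining again gives $|w_H-w_h|\le Ch^{-1/10}$.

For $H\ge h^8$, take a chain whose first step is from $h$ to $h^4$. It gives $w_H\ge\frac12w_h-2\exp(-h^{2/5}/3)$. By Lemma 3.3 this is bounded below by a positive constant for a large fixed $h$. The asymptotic formula now follows from Lemma 3.2. □

To prove the lower bounds in these lemmas, we show that successes seldom occur in separated pairs.

LEMMA 3.4. *Fix $p$. Let $\nu^{1/5}\le H\le2\nu$, $0\le\zeta\le H$ and $\bar y+\zeta\ge(\log\nu)^2$. Let $\Sigma\subset D(0,\rho e^H/3)$ be $\rho e^\zeta/4$-separated. Then*

$$\mathbf P_{H,y}\big(\mathsf S_x\cap\mathsf S_{x'}\text{ holds for some }x,x'\in\Sigma\text{ with }|x-x'|\ge\nu^{-p}\rho e^H\big)\le\nu^Ce^{-3(\bar y+\zeta)}.$$

With $\zeta=0$ and $\Sigma$ maximal, this bounds the probability of two well-separated successes anywhere in $D(0,\rho e^H/4)$.

PROOF. By monotonicity we may assume $y=\bar y$. Split $\Sigma$ into $\nu^C$ parts of diameter at most $\nu^{-p-13}\rho e^H$. It suffices to treat one pair of distant parts. Surround them by disjoint discs $A_1,A_2$ of radius $\nu^{-p}\rho e^H/10$, and apply Lemma 2.3 with $\theta=\nu^{-12}$.

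Put $u=(y+\zeta)/10$. Since $G_D\pi_{A_i}\le C\log\nu$, Lemma 2.1(a) and (2.4) show that all the clocks have deficit at least $y-u-1$, except with probability $4e^{-cu^2/\log\nu}+2e^{-\nu^2}$. This is at most $e^{-3(y+\zeta)}$.

At deficit $y-u-1$, (A) and a union bound show that each of the two independent families realizes some $\mathsf S_x$ with probability at most $\nu^Ce^{-2(y+\zeta)+2u}$. Square this bound. □

For the rest of the section, $\nu=H$, $|y|\le H^{3/5}$ and $\mathbf P=\mathbf P_{H,y}$. Lemma 2.1(a) gives

$$\mathbf Ee^{-2\bar Y^x_j}\le H^Ce^{-2y-2j},\qquad 1\le j\le H.\tag{3.2}$$

We use two families of subsets of $Q_H$.

(i) Translates of $Q_{H'}$, placed on a square lattice with gaps of width $\lceil\mathsf s_{H'}/H\rceil$. Here put $h=H'$, $a=b$ and $\zeta=0$.

(ii) The single points of $\lceil\rho e^\zeta\rceil\mathbb Z^2\cap Q_H$, with $\zeta=H^{1/4}$. Here put $h=h_*$ and take $a$ from (B).

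Let $T=H-h-H^{-12}$. Let $N$ count the members of the family that contain a success and whose corner $x$ satisfies $Y_j^x\ge a$ for all $j\in[0,T]$.

LEMMA 3.5. *For either family, $\mathbf E(N-1)_+\le H^Ce^{-2y-a-3\zeta}$.*

PROOF. Choose one success in each member counted by $N$. They form a $d_0$-separated set $\mathcal X_0$, where $d_0=\mathsf s_{H'}/H$ in (i) and $d_0=\rho e^\zeta$ in (ii). Put $d_i=2^id_0$, and let $\mathcal X_{i+1}$ be a maximal $d_{i+1}$-separated subset of $\mathcal X_i$.

Each point of $\mathcal X_i\setminus\mathcal X_{i+1}$ has another point of $\mathcal X_0$ at distance in $[d_i,2d_i)$. A grid cell of side $\lfloor d_i/2\rfloor$ contains at most one point of $\mathcal X_i$. Hence $(N-1)_+$ is at most the sum, over $O(H)$ values of $i$, of the number of cells containing such a point.

Fix $d=d_i$. Let $j$ be the largest integer at most $T$ with $d\le H^{-14}\rho e^{H-j}$. Then $j\ge1$, $d\ge H^{-33}\rho e^{H-j}$ and $H-j>H^{1/4}$, and there are at most $H^Ce^{2j}$ cells.

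By (2.5), the corner $x$ of a counted cell satisfies $\bar Y_j^x\ge a-1$. This holds for all cells outside an event of probability $e^{CH-H^2}$, which is negligible because $N\le e^{2H}$. By Lemmas 2.4 and 3.4, the probability that a given cell is counted and satisfies this inequality is at most

$$H^C\,\mathbf E\big[e^{-3(\bar Y_j^x+\zeta)};\bar Y_j^x\ge a-1\big]+2e^{-H^2}\le H^Ce^{-a-3\zeta}e^{-2y-2j},$$

where we used (3.2). Sum over the cells and over $i$. □

PROOF OF LEMMA 3.2. Let $T=H-H'-H^{-12}$. Write $E_y$ for expectation when $Y$ is a standard Brownian motion started at $y$, and $X_j$ is the level with deficit $Y_j$ at height $H-j$. By (2.3) and the Cameron–Martin formula, for $F\ge0$,

$$\mathbf E[F(Y^x);X^x_T>0]=e^{-2y-2T}E_y\Big[F(Y)e^{2Y_T}\Big(\frac{X_0}{X_T}\Big)^{1/2}e^{-\frac38\int_0^TX_j^{-2}dj};\ \min X>0\Big].\tag{3.3}$$

When $|Y_T|\le2H'^{3/5}$, the square root equals $(1+O(H^{-1/10}))\chi_H/\chi_{H'}$.

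By reflection, Brownian motion killed at $a$ has transition density

$$\sqrt{\frac2{\pi T}}\,e^{-((y-a)^2+(z-a)^2)/2T}\sinh\frac{(y-a)(z-a)}T=(1+O(H^{-1/5}))(y-a)(z-a)\Pi_H(y),\tag{3.4}$$

for $y,z>a$, $|a|\le2b$ and $|z|\le2H^{3/10}$.

*Upper bound.* If $y<-b$, use $q_H\le1$. Otherwise, tile $Q_H$ by $(1+O(1/H))|Q_H|/|Q_{H'}|$ translates of $Q_{H'}$.

For each $j\in\{1,\dots,\lfloor T\rfloor,T\}$ take a net in $Q_H$ of mesh $H^{-14}\rho e^{H-j}$, with at most $H^Ce^{2j}$ points. By (3.2), the probability that $Y_j^x\le1-b$ for some such $j$ and some net point $x$ is at most $H^Ce^{-2y-2b}$. By (2.5), we may therefore assume that every tile corner satisfies $Y_j^x\ge-b$ at all these times.

Lemma 2.4 bounds the contribution of one tile, up to $2e^{-H^2}$, by the mean of $q_{H'}(z)$ on this barrier event, where $z=\bar Y_T^x-C/H$. By (A) and (3.2), the part with $z>H'^{3/5}$ contributes at most $H^C\exp(-H'^{3/20})$ to $f_H(y)$.

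On the remaining part apply (3.3), and drop the exponential of the integral. A path that respects the barrier at the listed times but reaches $1-2b$ must oscillate by $b-1$ within a unit interval. This has Brownian probability at most $CHe^{-cb^2}$, which is negligible since $f_{H'}\le H^C$. For the other paths use (3.4) with $a=1-2b$. Inserting (3.1) at both heights, we get

$$f_H(y)\le(1+CH^{-1/10})(y+2b)\Pi_H(y)\int(z+2b)_+f_{H'}(z)\,dz+H^{-10}.$$

Since $b\le H'^{2/5}$, the integral is at most $u_{H'}$.

*Lower bound.* We may assume $y>2b$. Use family (i), which has at least $(1-3/H)|Q_H|/|Q_{H'}|$ members, and the inequality

$$q_H(y)\ge\mathbf EN-\mathbf E(N-1)_+.\tag{3.5}$$

By Lemma 3.5, the last term contributes at most $H^Ce^{-b}$ to $f_H(y)$.

Bound $\mathbf EN$ from below by Lemma 2.4 and (3.3), keeping only paths with $\max Y\le H^{7/10}$. This discards Brownian probability at most $e^{-cH^{2/5}}$. On the remaining paths $X_j\ge M(H-j)/2$, so $\int_0^TX_j^{-2}dj\le CH^{-1/4}$. Now (3.4) with $a=b$ gives the claim, because $\int(z-2b)_+f_{H'}(z)\,dz\ge w_{H'}$. □

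PROOF OF LEMMA 3.3. Use family (ii) with $y\in[\sqrt H,2\sqrt H]$. In (3.3), keep only paths with $a\le Y\le H^{7/10}$ and $Y_T\in[a+1,a+2]$. They have Brownian probability at least $H^{-C}$, and $\int_0^TX_j^{-2}dj\le C$ on them. By Lemma 2.4 and (B), each point of the family is counted with probability at least $H^{-C}e^{-2y-2H}$.

Thus $\mathbf EN\ge H^{-C}e^{-2y-2\zeta}$, whereas $\mathbf E(N-1)_+\le H^Ce^{-2y-3\zeta}$ by Lemma 3.5. By (3.5), $f_H(y)\ge H^{-C}e^{-2\zeta}$ on this range of $y$, which proves the lemma. □

**4. A Poisson approximation.** We let $r\to\infty$ in the following two settings. The parameters $\eta\in\mathbb R$ and $\alpha>0$ may depend on $r$, provided that they converge within these ranges.

In (U), put $\ell=\log r$ and run the wired walk in $D(0,r)$ at level $X_0=m(\ell)+\eta$. Let $O\subset\{|\xi|<1/2\}$ be a disc or a finite union of squares. Put $K=\lfloor\ell^{9/20}\rfloor$ and $\omega=1$.

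In (C), put $\rho=\alpha r^{1/2}(\log r)^{-1/8}$ and $O=\{|\xi|<2\lambda\}$, for a fixed $\lambda\ge2$. Run the SRW up to a time $\sigma\le\tau(2\lambda r)$ described below. Put $K=\lfloor\ell^{3/4}\rfloor$ and $\omega=\sqrt K$.

In both cases let $\nu=\ell$ and $R=re^{-K}$, and define $H$ by $\rho e^H=R\exp(-\ell^{-12})$. Then $H$ is admissible and $H\sim\ell$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\exp(-K\ell^{1/100}))$. Such errors survive multiplication by $e^{CK}$.

Fix a large constant $p$. Let $\Gamma\ni0$ be the grid of lattice lines with spacing $\lceil R\ell^p\rceil$. It cuts the plane into *squares* $\Delta$. Let $\mathcal F$ be generated by the sequence of visits to $\Gamma$ (and, in (U), to the wired vertex) up to the terminal time. In (C), we require $\sigma$ to be a visit to $\Gamma$ whose index is a stopping time for this sequence. Given $\mathcal F$, the excursions into different squares are independent.

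Place *boxes* $Q=x_Q+Q_H$ on a square lattice, with gaps of width $\lceil R\ell^{-p}\rceil$. The *cell* of $Q$ is the corresponding fundamental square. Put $s=13\log\ell$. The *core* of a disc $A$ with center $x$ is the set $\{G_A(x,\cdot)\ge s\}$. It carries the measure $\pi_s$ of Section 2.

The core of $A_Q=D(x_Q,R\ell^{13})$ is within distance $O(1)$ of $D(x_Q,R)$. Let $\pi_Q$ be its measure, put $X_Q=\sqrt{2L(\pi_Q)}$, and let $y_Q$ be the deficit of $X_Q$ at height $H$. Define

$$z_Q=2K+X_Q-X_0\ \text{ in (U)},\qquad z_Q=2K-X_Q\ \text{ in (C)}.$$

Up to $o(1)$, the deterministic difference $y_Q-z_Q$ equals $\eta-\frac12\log\ell$ in (U), and $4\log\alpha-\log\ell-\frac12\log2$ in (C). Put

$$\Psi(z)=\omega ze^{2K-2z},\qquad\bar\Psi(z)=\omega(|z|+\ell^{1/10})e^{2K-2z},\qquad\Theta=\ell^{0.11},\qquad I=[\Theta,K^{0.53}].$$

Let $y$ and $z$ be related as $y_Q$ and $z_Q$ are. By Proposition 3.1,

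$$q_H(y+O(1/\ell))=(1+o(1))\,\beta\,|Q_H|r^{-2}\,\Psi(z),\qquad z\in I,\tag{4.1}$$

where $\beta=2\pi^{-1/2}w_He^{-2\eta}$ in (U) and $\beta=2\sqrt{2/\pi}\,w_H\alpha^{-8}$ in (C). The left side is at most $C|Q_H|r^{-2}\bar\Psi(z)$ for $-\ell^{1/10}\le z\le K^{0.53}$. For $K^{0.53}<z\le11\ell$ the same bound holds with $\ell^C$ in place of $C$, by (A).

The continuum analog of $z_Q$ is defined as follows. In (U), let $z(\xi)=2K+\Phi_K(\xi)$, where $\Phi_K(\xi)$ is the average over the circle of radius $e^{-K}$ about $\xi$ of the zero-boundary Gaussian free field in the unit disc. It has variance $K+\log(1-|\xi|^2)$. In (C), let $z(\xi)=2K-X_K^\vartheta(\xi)$ with $\vartheta=\sigma/(2r^2)$.

PROPOSITION 4.1. *Under the coupling of Lemma 4.2 below, put $\mathcal W=\int_O\Psi(z(\xi))\mathbb 1_{\{z(\xi)\in I\}}d\xi$. Then*

$$\mathbf P(\text{there is no success in }rO)=\mathbf Ee^{-\beta\mathcal W}+o(1),\tag{4.2}$$

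$$\int_O\bar\Psi(z(\xi))\mathbb 1_{\{z(\xi)\notin I\}}\,d\xi\to0\quad\text{in probability}.\tag{4.3}$$

*In (C), (4.3) holds for any random time $\vartheta\le\tau_{2\lambda}$ as well.*

The next two lemmas are proved at the end of the section. Put $\Lambda(\xi)=1$ in (U) and $\Lambda(\xi)=\log(7\lambda/|\xi|)$ in (C).

LEMMA 4.2. (a) *There is a coupling such that, for each $\xi\in O$ with $r\xi$ in the cell of $Q$, w.o.p. $|z_Q-z(\xi)|\le\ell^{-1/20}$. In (C) this holds simultaneously for all terminal times up to $\tau(3\lambda r)$.*

(b) *We have $\mathbf E\bar\Psi(z(\xi))^2\le e^{CK}\Lambda(\xi)$ and*

$$\mathbf P(z(\xi)\le i)\le C\Lambda(\xi)e^{-2K+2i-i^2/2K},\qquad-K\le i\le2K.$$

*The right side gains a factor $(\omega\sqrt K)^{-1}$ when $|i|\le K$. In (C) these bounds hold for any random time $\vartheta\le\tau_{4\lambda}$.*

(c) *For $x\in rO$, $\mathbf P(\mathsf S_x)\le\ell^{C_1}(\rho/r)^2$, where $C_1$ does not depend on $p$.*

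Let $A$ be a disc of radius $R\ell^{O(1)}\ge R\ell^{13}$ that meets $rO$ and avoids the origin. Consider the excursions from $\partial A$ that reach its core, up to the terminal time in (U) and up to $\tau(3\lambda r)$ in (C). Let $N_A$ be their number. Their parts between the first and last visits to the core are called *pieces*.

Let $\mathcal G_A$ be generated by the path with each of these excursions replaced by its endpoints. Let $\mathbf P^N$ be the law of the pieces of the wired walk in $A$, conditioned to have exactly $N$ pieces.

LEMMA 4.3. *W.o.p., $sN_A\le C\ell^2$. On this event, for $N\le N_A$, the law of the first $N$ pieces given $\mathcal G_A$ is within a factor $1+o(1)$ of $\mathbf P^N$. Also, $\mathbf P^N$ is at most $C\ell$ times the unconditioned law at level $\sqrt{2s(N\vee1)}$.*

PROOF OF PROPOSITION 4.1. *Step 1: first moments.* Sum Lemma 4.2(b) over unit intervals. Since $\Theta^2/\sqrt K\to0$, we obtain

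$$\begin{aligned}\mathbf E[\bar\Psi(z(\xi));\,z(\xi)\ge-\ell^{1/10}]&\le\ell^C\Lambda(\xi),\\ \mathbf E[\bar\Psi(z(\xi));\,z(\xi)\ge-\ell^{1/10},\,z(\xi)\notin I]&\le o(1)\Lambda(\xi).\end{aligned}\tag{4.4}$$

The part of the second expectation above $I$ is smaller than any power of $\ell$. The bounds persist if the endpoints of $I$ are moved by 1. By Lemma 4.2(a), they also hold for $z_Q$.

There are at most $\ell^Ce^{2K}$ boxes. Hence, with probability tending to one, $z_Q\ge1-\ell^{1/10}$ for all of them; in (C) this holds up to time $\tau(3\lambda r)$. On this event, $z(\xi)<-\ell^{1/10}$ can occur only where the approximation in Lemma 4.2(a) fails. By Cauchy–Schwarz and Lemma 4.2(b), such $\xi$ contribute negligibly to the integral of $\bar\Psi$. This proves (4.3).

*Keep* a box if it lies in $rO$, the closure of $A_Q$ misses $\Gamma$, and its square is at distance at least $R\ell^{p+15}$ from the origin. The part of $rO$ outside the kept boxes is covered by $C\ell^{60-p}(r/\rho)^2$ discs of radius $\rho/2$. For large $p$, Lemma 4.2(c) shows that it contains a success with probability $o(1)$. By (4.4), it also contributes negligibly to $\mathcal W$.

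*Step 2: one box.* Let $Q$ be kept. Then $\mathcal F\subset\mathcal G_{A_Q}$. No piece is in progress at the terminal time, and the number $N$ of completed pieces is $\mathcal G_{A_Q}$-measurable.

Apply Lemma 4.3 to pass to $\mathbf P^N$, and then Lemma 2.4 with $j=s$. This is permitted because $N$ and $z_Q$ are $\mathcal O_s^{x_Q}$-measurable. Using Lemma 4.3 again to pass back, we get for any Borel set $J$,

$$\mathbf P(Q\text{ contains a success},\,z_Q\in J\mid\mathcal F)\le(1+o(1))\,\mathbf E\big[q_H(\bar y_Q-C/\ell);\,z_Q\in J\mid\mathcal F\big].$$

For $J=I$, the reverse inequality holds with $+C/\ell$. Both inequalities are up to additive errors whose mean is $O(\exp(-K\ell^{1/100}))$.

By Step 1 and the bounds following (4.1), the probability of a success in some kept box with $z_Q\notin I$ tends to zero.

Let $N_\Delta$ count the kept boxes $Q\subset\Delta$ that contain a success and have $z_Q\in I$. Let $\mathcal W_\Delta$ be the sum of $|Q_H|r^{-2}\Psi(z_Q)\mathbb 1_{\{z_Q\in I\}}$ over the kept boxes in $\Delta$. By (4.1),

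$$\mathbf E[N_\Delta\mid\mathcal F]=(1+o(1))\,\beta\,\mathbf E[\mathcal W_\Delta\mid\mathcal F],\tag{4.5}$$

up to errors whose sum over $\Delta$ tends to zero in $L^1$.

*Step 3: two boxes in one square.* We claim that

$$\sum_\Delta\mathbf P(N_\Delta\ge2)\le\ell^Ce^{-\Theta/2}.\tag{4.6}$$

Let $A$ be the disc of radius $R\ell^{p+14}$ about a corner of $\Delta$. Its core contains $\Delta$. Let $y(N)$ be the deficit of the level $\sqrt{2sN}$ at the height of $A$. By Lemmas 2.1(a) and 4.3, for each kept $Q\subset\Delta$,

$$\mathbf P^N\big(|z_Q-y(N)|\ge u+C\log\ell\big)\le C\ell e^{-cu^2/\log\ell}.\tag{4.7}$$

So, given $\mathcal G_A$, the value of $z_Q$ computed from all $N_A$ pieces is within $C\log\ell$ of $y(N_A)$ with probability at least $1/2$. Lemma 4.2 now gives

$$\mathbf P(y(N_A)\le i)\le\ell^Ce^{-2K+2i_+}.\tag{4.8}$$

Suppose that $N_\Delta\ge2$, and let $N$ be the number of pieces begun by the terminal time. Then three things hold:

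* $y(N_A)\le y(N)$.
* The first $N$ pieces produce successes in two different boxes of $\Delta$.
* Some kept $Q\subset\Delta$ has $z_Q\ge\Theta$, when $z_Q$ is computed from the first $N$ pieces in (U), or from the first $N-1$ pieces in (C).

Fix $N\le C\ell^2$ and condition on $\mathcal G_A$. If $y(N)\ge\Theta/2$, the second event has probability at most $\ell^Ce^{-3\bar y(N)}$, by Lemmas 3.4 and 4.3. If $y(N)<\Theta/2$, the third has probability at most $\ell^Ce^{-c\Theta^2/\log\ell}$, by (4.7). In either case, (4.8) bounds the probability of all three by $\ell^Ce^{-2K-\Theta/2}$. Summing over $N$ and $\Delta$ proves (4.6).

*Step 4: conclusion.* Put $p_\Delta=\mathbf P(N_\Delta\ge1\mid\mathcal F)$. Since $N_\Delta\le\ell^C$, (4.6) allows us to replace the left side of (4.5) by $p_\Delta$.

We have $\mathcal W_\Delta\le\ell^Ce^{-2\Theta}$ deterministically, so $\max_\Delta p_\Delta\to0$ in probability. Also $\mathbf E\sum\mathcal W_\Delta\le\ell^C$ by (4.4), and the $\mathcal W_\Delta$ are independent given $\mathcal F$. Hence $\sum\mathcal W_\Delta$ differs from its conditional mean by $o(1)$ in $L^2$. By conditional independence,

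$$\mathbf P(N_\Delta=0\text{ for all }\Delta)=\mathbf E\prod_\Delta(1-p_\Delta)=\mathbf E\exp\Big(-\beta\sum_\Delta\mathcal W_\Delta\Big)+o(1).$$

Finally, Lemma 4.2(a) and Step 1 show that $\sum\mathcal W_\Delta=(1+o(1))\mathcal W+o(1)$ in probability. This gives (4.2). □

PROOF OF LEMMA 4.2. *Case* (U). Part (b) is the Gaussian tail bound, and (c) is (A).

For (a), integrate (2.2) against $\pi=\pi_Q$:

$$X_Q^2=(X_0+\phi'(\pi))^2-\phi'(\pi)^2+\pi(\phi'^2)-\pi(\phi^2).$$

The last two terms have equal means. Each has variance $2\iint G_D^2\,d\pi\,d\pi\le CK^2$, because $\pi$ gives mass $O(1/R)$ to each edge. By the exponential tails of Gaussian quadratic forms, w.o.p. the last three terms sum to $O(K^2\ell^{1/50})$. Thus w.o.p.

$$X_Q=X_0+\phi'(\pi_Q)+O(\ell^{-0.08}).$$

The potential $G_D\pi_Q=G_D(x_Q,\cdot)-(G_{A_Q}(x_Q,\cdot)-s)_+$ is within $r^{-c}$ of the continuum potential of the uniform measure on the circle of radius $R$ about $x_Q$. The latter potential is $(C/R)$-Lipschitz. By strong approximation, each $\pi_{Q'}$ integrates such functions as the uniform measure on its circle does, up to $r^{-c}$.

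So the Gaussian vectors $(\phi'(\pi_Q))_Q$ and $(\Phi_K(x_Q/r))_Q$, which have $e^{O(K)}$ coordinates, have covariances within $r^{-c}$. Taking square roots of the covariance matrices couples them within $r^{-c'}$ w.o.p. Finally, $\Phi_K(\xi)-\Phi_K(x_Q/r)$ has variance $O(\ell^{-60})$. This proves (a).

*Case* (C). Local times increase with time, so for (b) we may run $W$ until it leaves the disc of radius $7\lambda$ about $\xi$. Put $K'=K+\log7\lambda$. The circle of radius $e^{-K}$ about $\xi$ is hit with probability at most $\Lambda(\xi)/K'$. Given that it is hit, $X_K(\xi)^2/2$ is exponential with mean $K'$. This gives (b).

The wired walk in $D(0,6\lambda r)$ at level $\sqrt2$ hits the origin with probability at least $c/\ell$, and afterwards runs as an SRW until it exits. Hence:

$$\text{increasing events are at most }C\ell\text{ times more likely for the SRW up to }\tau(3\lambda r)\text{ than for this wired walk.}\tag{4.9}$$

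Its deficit is $O(\log\ell)$, so (c) follows from (A). By (4.9) and Lemma 2.1(a), also $X_Q\le C\ell$ w.o.p.

For (a), couple so that w.o.p. $|S_i-rW_{i/2r^2}|\le C\log r$ for all $i\le\tau(3\lambda r)$. Put $\delta=\ell^{-8}$. Count the traversals of $[s-\delta,s+\delta]$, in either direction, by $G_{A_Q}(x_Q,\cdot)$ along the cable walk. This function is harmonic near level $s$. So successive traversals add independent exponential variables of mean $\delta$ to $L(\pi_Q)$. By Bernstein's inequality, w.o.p. $L(\pi_Q)$ stays within $\ell^{-2}$ of $\delta$ times the count, at all times.

The same holds with $\delta\pm\ell^{-50}$ in place of $\delta$. It also holds for $\frac12X_K(\xi)^2$ and the traversals by $\log(R\ell^{13}/|rW-r\xi|)$. Near level $s$, the two level processes differ by $O(\ell^{-60})$. The Brownian count therefore lies, up to an additive constant, between the counts of the walk for $\delta\pm\ell^{-50}$. It follows that $|X_Q^2-X_K(\xi)^2|\le C\ell^{-2}$, which proves (a). □

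PROOF OF LEMMA 4.3. Successive pieces add independent exponential variables of mean $s$ to $L(\pi_s)$. By Lemma 2.1(a), and (4.9) in case (C), w.o.p. $L(\pi_s)\le C\ell^2$. This gives the bound on $N_A$.

The second statement is a variant of Lemma 2.4 of [10]. Consider an excursion from $v$ to $v'$ whose piece runs from $w$ to $w'$. Its weight is $\mu_w(v)\mu_{w'}(v')$ times a factor depending only on the piece. Given $\mathcal G_A$ the pieces are independent. By Lemma 2.2(a), each has density $1+O(\ell^{-12})$ with respect to its law for the wired walk, and there are at most $C\ell^2$ of them.

Finally, at level $\sqrt{2s(N\vee1)}$ the number of pieces is Poisson with mean $N\vee1$. It equals $N$ with probability at least $c/\ell$. □

**5. The unvisited vertices of a wired disc.** In (U), a vertex $x$ is unvisited at level $X$ with probability exactly $\exp(-X^2/2G_D(x,x))$. Since $G_D(x,x)\le H+C$ and $G_D(0,0)\ge H-C$ at height $H$, both (A) and (B) hold. By Proposition 3.1, $w_H$ converges as $H\to\infty$ to some $w_U\in(0,\infty)$.

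Let $v_K(\xi)$ be the variance of $\Phi_K(\xi)$. By [21], Theorem 1.1, applied to circle averages of $-\Phi$, the measures

$$(2v_K+\Phi_K)\,e^{-2\Phi_K-2v_K}\,d\xi$$

converge weakly in probability to the critical Liouville measure of [12]. This measure is locally finite and almost surely charges every open set. Let $\mathcal Z$ be $(1-|\xi|^2)^2$ times this measure.

PROPOSITION 5.1. *Let $O\subset\{|\xi|<1/2\}$ be a disc or a finite union of squares, with $\mathcal Z(\partial O)=0$ a.s. If $\eta_r\to\eta$, the probability that the wired walk in $D(0,r)$ at level $m(\log r)+\eta_r$ covers $rO$ converges to*

$$\mathbf E\exp\big(-2\pi^{-1/2}w_Ue^{-2\eta}\mathcal Z(O)\big).$$

PROOF. We have $2v_K+\Phi_K=z(\xi)+O(1)$, which is $(1+o(1))z(\xi)$ when $z(\xi)\in I$. By (4.3), the other values of $z(\xi)$ are negligible. So $\mathcal W\to\mathcal Z(O)$ in probability, and (4.2) applies. □

All but countably many horizontal lines, vertical lines and circles about the origin are a.s. $\mathcal Z$-null. So the sets $O$ above suffice to determine convergence of random closed sets. In the disc $\{|\xi|<1/2\}$, the rescaled unvisited set therefore converges in law to a Cox process $\Xi_\eta$ with intensity $2\pi^{-1/2}w_Ue^{-2\eta}\mathcal Z$.

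**6. Proof of Theorem 1.1.** We first verify the assumptions of Section 3 for covered discs.

LEMMA 6.1. *Estimates* (A) *and* (B) *hold in case* (C).

PROOF. For (B), take $a=-4h_*-3$. The level is then $m+2h_*\ge m(\ell+h_*)$. By Proposition 5.1, $D(0,\rho)$ is covered with probability at least $c$.

For (A) we use many small discs, as in Lemma 3.2 of [9]. We may assume that $y\ge-H$ and that the level is positive. Put $\nu=\lceil H+|y|\rceil$. On $\mathsf S_x$, the disc $D(x,\rho/2)$ is covered. Place in it $10\nu$ disjoint discs $A_i$ of radius $\rho/(100\nu)$. Let $B_i$ be the concentric discs that are smaller by a factor $\nu^{-12}$.

We claim that for a large constant $C_2$, the wired walk in $A_i$ at level $X_1=m-C_2\log\nu$ covers $B_i$ with probability at most $1/2$. To see this, apply Lemma 2.3 to $B_i$ and the concentric disc ten times smaller. By Lemmas 2.1(a) and 2.2(b), with probability at least $0.9$ all the clocks correspond to levels below $X_1+C\sqrt{\log\nu}$. The radius $R'$ of $B_i$ satisfies $m(\log R')\ge m-28\log\nu$. For large $C_2$, Proposition 5.1 shows that at such levels the smaller disc is covered with probability at most $0.1$. This proves the claim.

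Now apply Lemma 2.3 to the pairs $(A_i,B_i)$. If $\mathsf S_x$ occurs, then either all $10\nu$ independent families cover their discs at level $X_1$, or some clock exceeds $X_1^2/2$. Since $G_D\pi_{A_i}\le H+C\log\nu$, Lemma 2.1(a) and (2.4) give

$$\mathbf P_{H,y}(\mathsf S_x)\le2^{-10\nu}+10\nu e^{-\nu^2}+20\nu\exp\Big(-\frac{(2H+y-C\log\nu)_+^2}{2(H+C\log\nu)}\Big).$$

Both bounds in (A) follow from the inequality $(2\gamma+u)_+^2/2\gamma\ge2\gamma+2u+u_+^2/2\gamma$, with $\gamma=H+C\log\nu$. □

LEMMA 6.2. *In case* (C), *$w_H$ converges to a constant $w_C\in(0,\infty)$ as $\rho\to\infty$ and $H\to\infty$ through admissible values.*

PROOF. Fix a large $h$. Under $\mathbf P_{h,y}$, the level is $m(\ell+h)+\eta+o(1)$ with $\eta=-4h-y$. The box $Q_h$ contains a success exactly when one of its points is at distance at least $\rho$ from the unvisited set. So as $\rho\to\infty$, $q_h(y)$ converges to the probability that

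$$\max_{\xi\in[0,\lceil h\rceil^{-60}]^2}\operatorname{dist}(\xi,\Xi_\eta)\ge e^{-h},$$

unless this maximum has an atom at $e^{-h}$. For given $\eta$ and $\lceil h\rceil$ there are only countably many atoms. By Fubini's theorem, for almost every $h$ the convergence holds for almost every $y$.

For such $h$, $w_h$ converges as $\rho\to\infty$, by bounded convergence. Proposition 3.1 gives $|w_H-w_h|\le Ch^{-1/10}$ and $c\le w_H\le C$. Let $h\to\infty$. □

We put $\kappa=2\sqrt{2/\pi}\,w_C$, so that $\beta\to\kappa\alpha^{-8}$ in Proposition 4.1.

In (C), $\Psi(z(\xi))$ is the density of $\mu_K^\vartheta$, except where $X_K^\vartheta=0$. By (4.3), the points with $z(\xi)\notin I$ carry negligible mass in total variation. By (4.4), so does any fixed strip of width $O(e^{-K})$. In particular, the conventions of [14] for unvisited circles, and for circles crossing the boundary, give the same limit as ours.

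The function $\bar\Psi$ is decreasing, and $\Psi$ is decreasing on $[1/2,\infty)$. Hence (4.3) also gives, for random times $\vartheta\le\vartheta'\le\tau_{2\lambda}$,

$$\sup_{O'\subset O}\big(\mu_K^\vartheta(O')-\mu_K^{\vartheta'}(O')\big)_+\to0\quad\text{in probability}.\tag{6.1}$$

LEMMA 6.3. *The total mass of $\mu_K^1$ converges in probability to some $\widetilde Z\in(0,\infty)$.*

PROOF. It suffices to work on $\{1<\tau_\lambda\}$ for each $\lambda$. Let $\varphi$ be continuous and supported in a disc of radius $\delta$. Suppose that $W_1$ is at distance at least $\delta$ from this disc. Then, given the path up to time 1, with probability at least $c(\delta,\lambda)$ it stays at distance $\delta/2$ from the disc until time $\tau_\lambda$. In that case $\mu_K^1(\varphi)=\mu_K^{\tau_\lambda}(\varphi)$ for large $K$. By Jego's theorem, $\mu_K^1(\varphi)$ is therefore Cauchy in probability on the event that $W_1$ is at this distance.

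A partition of unity now handles all the mass except that within $4\delta$ of $W_1$. By (6.1) and the nonatomicity of the limit of $\mu_K^{\tau_\lambda}$, this remainder is small when $\delta$ is small. So the total mass converges to a finite limit.

On $\{\tau_\delta<1\}$, (6.1) shows that the limit is at least the mass of the chaos at time $\tau_\delta$, which is positive. Let $\delta\to0$. □

PROOF OF (1.3). Fix a small $\varepsilon>0$ and take $\lambda=2$. Let $\sigma_\pm$ be the first visit to $\Gamma$ outside $D(0,(1\pm\varepsilon)r)$. For large $r$,

$$\tau((1-2\varepsilon)r)\le\sigma_-\le\sigma_+\le\tau((1+2\varepsilon)r).$$

With probability tending to one, $\sigma_-/2r^2\le\tau_1\le\sigma_+/2r^2$. Proposition 4.1, (6.1) and Jego's theorem give

$$\limsup_{r\to\infty}\mathbf P\big(\mathcal R((1+2\varepsilon)r)<\rho\big)\le\mathbf Ee^{-\kappa\alpha^{-8}Z}\le\liminf_{r\to\infty}\mathbf P\big(\mathcal R((1-2\varepsilon)r)<\rho\big).$$

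Replacing $r$ by $r/(1\pm2\varepsilon)$ changes $\alpha$ by a factor $1+O(\varepsilon)$. The middle term is continuous in $\alpha$, so (1.3) follows as $\varepsilon\to0$. □

PROOF OF (1.2). Put $r=\sqrt{n/2}$. Then

$$\alpha n^{1/4}(\log n)^{-1/8}=(2^{1/8}\alpha+o(1))\,r^{1/2}(\log r)^{-1/8}.$$

We must approximate time $n$ by a stopping time of the kind allowed in Section 4. Let $0=t_0<t_1<\cdots$ be the visits to $\Gamma$, and define the clock

$$a_i=\sum_{j\le i}\mathbf E[t_j-t_{j-1}\mid S_{t_{j-1}}].$$

Let $\sigma_\pm$ be the first $t_i$ at which $a_i\ge(1\pm\varepsilon)n$ or $|S_{t_i}|\ge\lambda r$.

The process $t_i-a_i$ is a martingale. By Kac's moment formula, its conditional variances are at most $C(R\ell^p)^2(a_i-a_{i-1})$. So its variance at $\sigma_\pm$ is $o(n^2)$. Outside an event whose probability vanishes as $n\to\infty$ and then $\lambda\to\infty$,

$$(1-2\varepsilon)n\le\sigma_-\le n\le\sigma_+\le(1+2\varepsilon)n.$$

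Time $n$ corresponds to $\vartheta=1$. Proposition 4.1, (6.1) and Lemma 6.3 give the same two inequalities as in the proof of (1.3). Here $\widetilde{\mathcal R}(\lfloor(1\pm2\varepsilon)n\rfloor)$ replaces $\mathcal R((1\pm2\varepsilon)r)$, and the middle term is $\mathbf E\exp(-\kappa\widetilde Z/2\alpha^8)$. Let $\varepsilon\to0$ as before. □

**7. Proof of Theorem 1.2.** Take $\rho=r^{1/2}(\log r)^a$ with $a>0$ fixed. The comparison (4.9) applies to this $\rho$ too, and the wired walk now has deficit $(4a-\frac12)\log\log r+O(1)$. By (A) and a union bound,

$$\mathbf P(\mathcal R(r)\ge\rho)\le(\log r)^{C-8a}$$

for large $r$, with $C$ independent of $a$. For large $a$ this is summable along $r=e^j$. The Borel–Cantelli lemma and monotonicity give the upper bound for $\mathcal R$.

For the lower bound we use independent trials, as in Section 2 of [9]. By (1.3), $\mathcal R(e^j)\ge e^{j/2}j^{-1/8}$ with probability at least $c$ for large $j$. Between the times $\tau(2(i-1)e^j)$ and $\tau(2ie^j)$, the walk leaves the disc of radius $e^j$ about its starting position. By the strong Markov property,

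$$\mathbf P\big(\mathcal R(2je^j)<e^{j/2}j^{-1/8}\big)\le(1-c)^j.$$

This is summable, which gives the lower bound for $\mathcal R$.

Finally, almost surely $\tau(\sqrt n/\log n)\le n\le\tau(\sqrt n\log n)$ for all large $n$. This transfers both bounds to $\widetilde{\mathcal R}(n)$. □
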